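\documentclass[prb,aps,onecolumn]{revtex4-2}
\usepackage{amsmath,amssymb}
\newcommand{\Q}{{\bf Q}}
\newcommand{\av}[1]{\langle #1\rangle}
\begin{document}

\title{Electronic static structure factor of crystals beyond Hartree-Fock:\\ rigorous bounds for the exact ground state}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Wannier-function formula for the incoherent scattering function $S_{inc}(\Q)$ of a crystal applies only to insulators, and only at the Hartree-Fock level. We prove two bounds for the exact Coulomb ground state of an arbitrary crystal, insulating or metallic. The first is $S_{inc}(\Q)\ge Q^2/(Q^2+\kappa^2)$ at every momentum transfer. The second is that $S_{inc}(\Q)/Q^4$ is integrable over all of momentum space. Both are uniform in the size of the crystal, and neither assumes a gap, a dielectric function, weak coupling or decay of correlations. As a consequence, the relative amount by which the Hartree-Fock benchmark of an insulator such as LiF can exceed the exact value is bounded, and falls at least as fast as $Q^{-2}$. For a determinant with a Fermi surface it diverges at small $Q$. The bounds also give a two-sided area law for charge fluctuations in every crystal. The same method proves the conjectured surface-order bound on the number variance in balls for the periodic classical Coulomb gas in three dimensions.
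\end{abstract}
\maketitle

\section{INTRODUCTION}
\label{intro}

X-ray scattering measures how the electrons of a solid avoid one another. For $N$ electrons at positions ${\bf r}_j$, let $\hat\rho_\Q=\sum_j e^{i\Q\cdot{\bf r}_j}$. The static structure factor and the incoherent scattering function, from which the Bragg peaks have been removed, are
\begin{equation}
S(\Q)=\frac{\av{|\hat\rho_\Q|^2}}{N},\qquad
S_{inc}(\Q)=S(\Q)-\frac{|\av{\hat\rho_\Q}|^2}{N}.
\label{def}
\end{equation}
In a finite system $S_{inc}(0)=0$, because $N$ is fixed. Whether $S_{inc}$ tends to zero when the crystal is first made infinite, and how fast, is a question about screening in the many-body ground state.

Shukla~\cite{shukla} expressed $S_{inc}$ of an infinite insulator as a lattice sum over Hartree-Fock (HF) Wannier functions, and tabulated it for LiF. Calzuola {\em et al.}~\cite{calz} used these values as the reference from which to measure correlation effects. Two extensions were left open in Ref.~\cite{shukla}: to the correlated ground state, and to metals. The small-$Q$ region has since attracted attention through the quantum weight~\cite{onishi}, which has been measured in LiF and diamond~\cite{balut}.

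Later work on the correlated problem is of three kinds. Quantum Monte Carlo and coupled-cluster calculations treat finite cells, and reach the infinite solid by assuming a form for the structure factor at small $Q$~\cite{finite}. Optical sum rules bound the structure factor, or the localization length, in terms of the gap and the dielectric function~\cite{onishi,balut,souza}, which must be supplied from elsewhere. Screening sum rules follow once the correlations are assumed to decay fast enough~\cite{martin}. The accepted picture is that $S_{inc}\propto Q^2$ in metals as well as in insulators~\cite{pines,onishi}, so that the variance of the charge in a ball of radius $R$ grows as $R^2$. We know of no derivation of this area law from the Coulomb Hamiltonian alone. Even for the classical three-dimensional Coulomb gas it is stated as a conjecture in Ref.~\cite{cohen}. The best bound we know of there is $R^2\ln R$, which Lachi\`eze-Rey~\cite{lachieze} deduced from estimates of Serfaty~\cite{serfaty}.

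In this paper we bound the exact $S_{inc}$ from both sides, for all electrons and point nuclei, with no hypothesis on the nature of the ground state. The bounds are strong enough to prove the area law, and to show where an HF benchmark has the right order of magnitude and where it cannot.

Section~\ref{theory} defines the model and states the theorem. Section~\ref{results} derives its consequences, and Sec.~\ref{conclusion} concludes. The proof of the theorem is in the Appendix.

\section{THEORY}
\label{theory}

We use atomic units. A crystal is specified by a Bravais lattice $\mathcal L$ and finitely many fixed point nuclei per cell, with charges $Z_\alpha>0$ adding up to an integer $Z$. We impose periodic boundary conditions on the supercell $\Lambda=\mathbb R^3/L\mathcal L$, where $L\ge2$ is an integer. The supercell has volume $|\Lambda|$ and holds $N=ZL^3$ electrons, of mean density $n=N/|\Lambda|$. Sums over $\Q$ run over its reciprocal lattice. The Hamiltonian of $M$ spin-$\frac12$ electrons is
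\begin{equation}
H_M=\sum_{j=1}^M\Big[-\tfrac12\Delta_j+V({\bf r}_j)\Big]+\sum_{i<j}v({\bf r}_i-{\bf r}_j),\qquad
v({\bf r})=\frac{4\pi}{|\Lambda|}\sum_{\Q\ne0}\frac{e^{i\Q\cdot{\bf r}}}{Q^2}.
\label{ham}
\end{equation}
Here $V({\bf r})=-\sum_\alpha Z_\alpha v({\bf r}-{\bf R}_\alpha)$, summed over the nuclei in $\Lambda$. This function is $\mathcal L$-periodic and independent of $L$. Everything below also holds for jellium, $V=0$.

Suppose the ground state is approximated by a determinant with $n_c=Z/2$ doubly occupied Wannier functions $|\alpha({\bf R})\rangle$ per cell. The result of Ref.~\cite{shukla} is then
\begin{equation}
S^{HF}_{inc}(\Q)=1-\frac1{n_c}\sum_{\alpha,\beta=1}^{n_c}\sum_{{\bf R}\in\mathcal L}
\big|\langle\beta({\bf R})|e^{i\Q\cdot{\bf r}}|\alpha({\bf 0})\rangle\big|^2 .
\label{hf}
\end{equation}
Our main result makes no approximation.

\medskip\noindent{\bf Theorem.} {\em For every crystal there are finite positive constants $\kappa$ and $C_0$, independent of $L$, such that every ground state of $H_N$ satisfies}
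\begin{equation}
S_{inc}(\Q)\ \ge\ \frac{Q^2}{Q^2+\kappa^2}\qquad\text{\em for every }\Q\ne0,
\label{lower}
\end{equation}
\begin{equation}
\frac1{|\Lambda|}\sum_{\Q\ne0}\frac{S_{inc}(\Q)}{Q^4}\ \le\ \frac1{|\Lambda|}\sum_{\Q\ne0}\frac{S(\Q)}{Q^4}\ \le\ C_0 .
\label{upper}
\end{equation}

Equation (\ref{upper}) is a statement about the instantaneous electrostatic potential $U({\bf r})=\sum_jv({\bf r}-{\bf r}_j)$. By Parseval's identity,
\begin{equation}
\frac1{|\Lambda|}\int_\Lambda\av{U({\bf r})^2}\,d{\bf r}=\frac{(4\pi)^2n}{|\Lambda|}\sum_{\Q\ne0}\frac{S(\Q)}{Q^4}.
\label{parseval}
\end{equation}
A bound on the energy per cell controls only the electric field, that is, the sum with $Q^{-2}$ in place of $Q^{-4}$. To gain two more powers of $Q$ we change the number of electrons. Inserting an electron shows that $U$ is rarely very negative. Removing one shows that $U$ is rarely very positive {\em at the positions of the electrons}. An inequality valid for every configuration turns these two facts into a bound on $\int U^2$.

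The closest precedent is the work of Cohen and Hern\'andez~\cite{cohen}, who bound $\int|U|$ for the classical gas by resampling one particle. A first moment does not give Eq.~(\ref{upper}). The configuration inequality and the quantum estimates are the new steps. Weighted removal of one electron is a familiar device in the theory of atoms~\cite{lieb}.

For Eq.~(\ref{lower}) we follow the idea of Mihara and Puff~\cite{puff}, who bounded the structure factor of a quantum liquid by means of its third frequency moment. What we add is a proof that this moment is bounded uniformly in $L$, despite the range of $v$ and the singularities at the nuclei. That proof relies on the estimates for $U$.

\section{RESULTS AND DISCUSSION}
\label{results}

Below, $c$ and $C$ denote positive constants independent of $L$.

\subsection{The infinite crystal}

By Eq.~(\ref{upper}), the measures $(2\pi)^3|\Lambda|^{-1}\sum_{\Q\ne0}S_{inc}(\Q)\delta_\Q$ are uniformly bounded on bounded sets. Every sequence of ground states with $L\to\infty$ therefore has a subsequence along which they converge to a measure $\sigma$. When the limit is a function, $d\sigma=S_{inc}(\Q)\,d\Q$. Testing against continuous functions of compact support gives
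\[
\int Q^{-4}d\sigma\le(2\pi)^3C_0,\qquad d\sigma\ge\frac{Q^2}{Q^2+\kappa^2}\,d\Q .
\]
In particular $\sigma$ has no weight at the origin. Let $\bar S(\delta)=3\sigma(\{Q<\delta\})/4\pi\delta^3$ be the mean of $S_{inc}$ over the ball of radius $\delta$. Since $\sigma(\{Q<\delta\})\le\delta^4\int_{Q<\delta}Q^{-4}d\sigma$, we obtain
\begin{equation}
\bar S(\delta)\ge c\,\delta^2\quad(\delta\le1),\qquad \lim_{\delta\to0}\frac{\bar S(\delta)}{\delta}=0 .
\label{mean}
\end{equation}
The exact $S_{inc}$ of any infinite crystal thus vanishes faster than linearly, in the mean. If it follows a power law $Q^s$, then $1<s\le2$.

If the ground state is unique and has a gap $E_g$, the $f$-sum rule gives the familiar bound $S_{inc}\le Q^2/2E_g$. For gapped crystals the power of $Q$ in Eq.~(\ref{lower}) is therefore optimal at small $Q$.

\subsection{The Hartree-Fock benchmark for insulators}

Let $\lambda^2=n_c^{-1}\sum_\alpha(\av{r^2}_\alpha-|\av{{\bf r}}_\alpha|^2)$ be the mean spread of the Wannier functions. In Eq.~(\ref{hf}) keep only the terms with $\beta=\alpha$ and ${\bf R}=0$. For a real random variable $\theta$ one has $1-|\av{e^{i\theta}}|^2\le{\rm Var}\,\theta$, so $S^{HF}_{inc}\le\min(1,\lambda^2Q^2)$. Dividing by Eq.~(\ref{lower}) gives
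\begin{equation}
\frac{S^{HF}_{inc}(\Q)-S_{inc}(\Q)}{S_{inc}(\Q)}\ \le\ \kappa^2\min\Big(\lambda^2,\frac1{Q^2}\Big)
\label{envelope}
\end{equation}
for every supercell and every $\Q\ne0$.

The left side is the relative correlation contribution of Ref.~\cite{shukla}, with the exact value in place of the measured one. For LiF that work found 88\% at $Q=0.517$ a.u., and about 3\% or less beyond $Q=3.7$ a.u. Equation (\ref{envelope}) proves that the overestimate stays bounded as $Q\to0$ and has a decreasing envelope, for every insulator with Wannier functions of finite spread. We have not evaluated $\kappa$, so we make no numerical comparison with these data.

\subsection{The Hartree-Fock benchmark for metals}

For a determinant of Bloch orbitals, let $\Pi_{\bf k}$ project on the cell-periodic parts of the occupied spin orbitals at ${\bf k}$, and let $\nu({\bf k})$ be its rank. The Bloch form of Eq.~(\ref{hf}) is~\cite{onishi}
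\[
Z\,S^{HF}_{inc}(\Q)=\big\langle{\rm Tr}\,\Pi_{\bf k}(1-\Pi_{{\bf k}+\Q})\big\rangle_{BZ},
\]
where the bracket is the Brillouin-zone average. The trace of a product of two projectors is at most the smaller rank. Hence
\[
Z\,S^{HF}_{inc}(\Q)\ge\tfrac12h(\Q),\qquad h(\Q)=\big\langle|\nu({\bf k}+\Q)-\nu({\bf k})|\big\rangle_{BZ}.
\]
Suppose there is a Fermi surface, in the sense that $\nu$ is not constant almost everywhere. Then $h$ is continuous and not identically zero. The triangle inequality gives $h(2\Q)\le2h(\Q)$. The ball average $\bar h$ is therefore positive and obeys $\bar h(\delta)\ge\bar h(2\delta)/2$, so $\bar h(\delta)\ge c\,\delta$ for $\delta\le1$. With Eq.~(\ref{mean}),
\begin{equation}
\lim_{\delta\to0}\ \bar S^{HF}(\delta)/\bar S(\delta)=\infty .
\label{metal}
\end{equation}
The extension of Eq.~(\ref{hf}) to metals thus overestimates the exact result by an unbounded factor. The random phase approximation predicts this for the electron gas~\cite{pines}. Equation (\ref{metal}) establishes it for every crystal at every density.

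\subsection{Area law for charge fluctuations}

Let $N_R({\bf y})$ be the number of electrons in the ball of radius $R$ about ${\bf y}$. Take $R$ between 1 and a quarter of the shortest period of $\Lambda$. Then
\begin{equation}
cR^2\ \le\ \frac1{|\Lambda|}\int_\Lambda{\rm Var}\,N_R({\bf y})\,d{\bf y}\ \le\ 64\pi^2nC_0R^2 .
\label{area}
\end{equation}
To see this, write the middle term as $n|\Lambda|^{-1}\sum_{\Q\ne0}\chi(Q)^2S_{inc}(\Q)$, where $\chi(Q)=4\pi(\sin QR-QR\cos QR)/Q^3$. The upper bound follows from $|\chi|\le8\pi R/Q^2$ and Eq.~(\ref{upper}). By Eq.~(\ref{lower}), the same term is at least
\[
n\int_{\mathcal B}d{\bf r}\int_{\Lambda\setminus\mathcal B}d{\bf r}'\,Y({\bf r}-{\bf r}'),
\]
where $\mathcal B$ is the ball and $Y$ is the periodized form of $\kappa^2e^{-\kappa r}/4\pi r$. Pairs of points at distance at most 2 already contribute $cR^2$.

Free fermions with a Fermi surface have a variance of order $R^2\ln R$~\cite{gioev}. Equation (\ref{area}) shows that the Coulomb interaction always removes the logarithm.

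The configuration inequality is not specific to quantum mechanics, and it also settles the classical problem with periodic boundary conditions.

\medskip\noindent{\bf Proposition.} {\em Fix the density and $\beta>0$. Let $N$ points in $\Lambda$ have the Gibbs weight $\exp[-\beta\sum_{i<j}v({\bf r}_i-{\bf r}_j)]$. Then Eq.~(\ref{upper}) holds with $C_0$ independent of $L$. Hence ${\rm Var}\,N_R({\bf y})\le CR^2$ for every ${\bf y}$ and every $R$ in the range above.}

\section{CONCLUSIONS}
\label{conclusion}

We have bounded the incoherent scattering function of the exact ground state of any crystal, from below at each momentum transfer and from above in integrated form. The bounds hold uniformly in the size of the crystal and use nothing but the Hamiltonian. They fix the order of the charge fluctuations, limit the overestimate made by the HF benchmark for insulators, and show that a benchmark with a Fermi surface fails at small $Q$.

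Three things remain open. The constants produced by the proof are too crude to replace the tabulated HF values for LiF. Without a gap, we obtain $S_{inc}=o(Q)$ in the mean, rather than the expected pointwise $O(Q^2)$. Finally, the quantum result assumes fixed nuclei and zero temperature.

\appendix
\section*{APPENDIX}
\setcounter{equation}{0}
\renewcommand{\theequation}{A\arabic{equation}}

\subsection*{1. Notation}

Positions are written $x,y,x_j$, and spatial integrals are over $\Lambda$ unless indicated. We put $f_\pm=\max(\pm f,0)$. Constants $C$ depend only on the crystal. The electron number $M$ is $N-1$, $N$ or $N+1$. In this Appendix $n=M/|\Lambda|$, which lies between two positive constants.

We use two standard facts. First, $H_M$ is self-adjoint on the antisymmetric functions in the Sobolev space $H^2$, and has a lowest eigenvalue $E_M$. Second, let $d(x)$ be the distance to the nearest nucleus. Hardy's inequality, applied with a fixed cutoff around each nucleus, gives
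\begin{equation}
\|\psi/d\|\le C(\|\nabla\psi\|+\|\psi\|).
\label{hardy}
\end{equation}
Since $|V|\le C/d$, it follows that $-\frac14\Delta+V\ge-C$.

Let $g_t(x)=(4\pi t)^{-3/2}e^{-x^2/4t}$, let $p_t$ be its periodization on $\Lambda$, and let $P_t=e^{t\Delta}$ be convolution with $p_t$. With $v_t=P_tv$, comparison of Fourier coefficients gives the Ewald splitting
\begin{equation}
v=v_1+w-\frac{4\pi}{|\Lambda|},\qquad w=4\pi\int_0^1p_t\,dt\ \ge0 .
\label{ewald}
\end{equation}
The function $v_1$ is smooth, even and positive definite. Moreover $|v_1|\le v_1(0)=4\pi|\Lambda|^{-1}\sum_{\Q\ne0}e^{-Q^2}/Q^2\le C$.

For a configuration $x_1,\dots,x_M$ define
\begin{gather*}
U=\sum_jv(\cdot-x_j),\qquad \phi_t=P_tU,\qquad \phi=\phi_1,\qquad \rho_t=\sum_jp_t(\cdot-x_j),\\
W=4\pi\int_0^1\rho_t\,dt,\qquad D=\sum_j|\nabla v_1(\cdot-x_j)|^2,\qquad m=1+P_4|U|,\qquad b=|\Lambda|+\int\phi_-^3 .
\end{gather*}
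Then $U=\phi+W-4\pi n$ and $\int U=0$. Positive definiteness gives $\sum_j\phi(x_j)\ge0$. Poisson's equation reads $\partial_t\phi_t=\Delta\phi_t=4\pi(n-\rho_t)\le4\pi n$. Hence, with $\phi_0=U$,
\begin{equation}
\phi_{t'}\le\phi_t+4\pi n(t'-t)\qquad(0\le t\le t').
\label{mono}
\end{equation}
For nondecreasing $G$, integration by parts gives $4\pi\int(\rho_t-n)G(\phi_t)=\int G'(\phi_t)|\nabla\phi_t|^2\ge0$. In particular,
\begin{equation}
n\int(\phi_t)_+^3\le\int\rho_t(\phi_t)_+^3,\qquad \int\rho_t(\phi_t)_-^3\le n\int(\phi_t)_-^3 .
\label{maxp}
\end{equation}

\subsection*{2. Inequalities valid for every configuration}

\noindent{\bf Lemma.} {\em For every configuration,}
\begin{align*}
&{\rm(a)}\quad \textstyle\int\rho_t\phi_-^3\le Cb\qquad(0<t\le4),\\
&{\rm(b)}\quad |\phi|+|\nabla\phi|+\rho_t\le Cm\qquad(\tfrac12\le t\le2),\\
&{\rm(c)}\quad \textstyle\sum_jm(x_j)^3\le C\big[\sum_j\phi_+(x_j)^3+b\big],\\
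&{\rm(d)}\quad \textstyle\int U^2\le C\big[\sum_jm(x_j)^3+b\big],\\
&{\rm(e)}\quad \textstyle\int D\le CM,\qquad\sum_jD(x_j)\le C\sum_jm(x_j).
\end{align*}

\noindent{\em Proof.} (a) For $1\le t\le4$, Eq.~(\ref{mono}) gives $\phi_-\le(\phi_t)_-+C$. By Eq.~(\ref{maxp}) and Jensen's inequality, $\int\rho_t(\phi_t)_-^3\le n\int(\phi_t)_-^3\le n\int\phi_-^3$. Since $\int\rho_t=M$, the claim follows.

For $t<1$, Eq.~(\ref{mono}) gives $\phi_-\le(\phi_{2-t})_-+C\le P_{1-t}\phi_-+C$. By Jensen's inequality and Eq.~(\ref{maxp}),
\[
\int\rho_t\phi_-^3\le4\int\rho_tP_{1-t}(\phi_-^3)+CM=4\int\rho_1\phi_-^3+CM\le Cb .
\]

(b) We have $\phi=P_1U$ and $\rho_t=n-\Delta P_tU/4\pi$. The kernels $g_1$, $|\nabla g_1|$ and $|\Delta g_t|$ are all at most $Cg_4$.

(c) Write $|U|=U+2U_-$. By Eq.~(\ref{mono}), $\phi_4\le\phi+C$ and $U_-\le\phi_-+C$. Therefore
\[
m\le\phi_++2P_4\phi_-+C .
\]
By Jensen's inequality and (a), $\sum_j(P_4\phi_-)(x_j)^3\le\int\rho_4\phi_-^3\le Cb$.

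(d) We have $|\phi|\le P_1|U|$. Regard $U$ as a periodic function on $\mathbb R^3$. Minkowski's integral inequality gives
\[
\big[P_1(|\phi|^3)(x)\big]^{1/3}\le\int_{\mathbb R^3}|U(z)|\,\big[(g_1*g_1^3)(x-z)\big]^{1/3}dz=C\,P_4|U|(x).
\]
The last step holds because $g_1^3\propto g_{1/3}$, $g_1*g_{1/3}=g_{4/3}$ and $g_{4/3}^{1/3}\propto g_4$. The first inequality in Eq.~(\ref{maxp}) now yields
\[
n\int\phi_+^3\le\sum_jP_1(\phi_+^3)(x_j)\le C\sum_jm(x_j)^3 .
\]
Next, $p_\tau\le(2/\tau)^{3/2}p_2$ for $\tau\le2$, and $(t+t')^{-3/2}$ is integrable over the unit square. Hence
\[
\int W^2=(4\pi)^2\int_0^1\!\!\int_0^1\sum_j\rho_{t+t'}(x_j)\,dt\,dt'\le C\sum_j\rho_2(x_j)\le C\sum_jm(x_j).
\]
Since $U^2\le C(1+\phi_+^3+\phi_-^3+W^2)$ and $m\ge1$, (d) follows.

(e) Let $k=|\nabla v_{1/2}|^2$. Then $\int k=4\pi v_1(0)\le C$, and $|\nabla v_1|^2\le P_{1/2}k$ by Jensen's inequality. This gives the first claim. By Young's inequality and (b),
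\[
\sum_jD(x_j)\le\int\rho_{1/4}\,(k*\rho_{1/4})\le C\int\rho_{1/4}^2=C\sum_j\rho_{1/2}(x_j)\le C\sum_jm(x_j).\qquad\square
\]

\subsection*{3. Removing and inserting an electron}

Let $\Psi$ be a normalized ground state of $H_M$, and put $\mu_M=E_M-E_{M-1}$. Let $\av{\cdot}$ be the average with respect to the spin-summed $|\Psi|^2$, which is symmetric in the positions. Let $F(x_1,\dots,x_M)$ be real and Lipschitz. Multiplying the Schr\"odinger equation by $F^2\Psi^*$ and integrating by parts gives
\begin{equation}
\langle F\Psi|H_M-E_M|F\Psi\rangle=\tfrac12\av{|\nabla F|^2}.
\label{ims}
\end{equation}
Here the left side is a quadratic form, $\nabla$ is the gradient in all $3M$ coordinates, and $F$ need not be symmetric.

{\em Removal.} By Eq.~(\ref{ewald}), the potential exerted on electron 1 by the others is
\begin{equation}
\sum_{j\ge2}v(x_1-x_j)=\phi(x_1)+W'-c_M,\qquad W'=\sum_{j\ge2}w(x_1-x_j)\ge0,
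\label{uone}
\end{equation}
where $c_M=v_1(0)+4\pi(M-1)/|\Lambda|\le C$. Let $F$ be symmetric in $x_2,\dots,x_M$. Then $F\Psi$ is antisymmetric in these electrons, so their energy is at least $E_{M-1}\av{F^2}$. Using $-\frac14\Delta_1+V\ge-C$ in Eq.~(\ref{ims}), we find
\begin{equation}
\tfrac14\|\nabla_1(F\Psi)\|^2+\av{F^2[\phi(x_1)+W']}\le(\mu_M+C)\av{F^2}+\tfrac12\av{|\nabla F|^2}.
\label{remove}
\end{equation}

{\em Insertion.} Let $\ell\le1$ be less than a quarter of the shortest vector of $\mathcal L$. For $y\in\Lambda$ put
\[
\Theta_y=\min\Big\{1,\ \big(\ell^{-1}\min_j|x_j-y|-1\big)_+\Big\}.
\]
This function of the configuration vanishes if an electron lies within $\ell$ of $y$, and equals 1 if none lies within $2\ell$. It satisfies $|\nabla\Theta_y|\le1/\ell$ and $1-\Theta_y^2\le e(4\pi)^{3/2}\ell^3\rho_{\ell^2}(y)$. The constant in Lemma (a) does not depend on $t$. We can therefore fix $\ell$, depending only on the crystal, so that for every configuration
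\begin{equation}
\int(1-\Theta_y^2)\,dy\le\frac{|\Lambda|}2,\qquad\int(1-\Theta_y^2)\,\phi_-(y)^3dy\le\frac b2 .
\label{holes}
\end{equation}

Fix a smooth, real, normalized radial function $f$ supported in $|x|<\ell$. Let $F_y$ be $\Theta_y$ times a real symmetric Lipschitz function. Antisymmetrize $f(x_0-y)F_y\Psi$, giving the new electron spin up. This produces $M+1$ terms. In each of them exactly one electron lies within $\ell$ of $y$, and it is a different electron in each. The terms thus live on disjoint sets, and there are no exchange contributions to the norm or to the energy.

Since $\Delta U\le4\pi n$, the mean value inequality gives $\int f(x-y)^2U(x)\,dx\le U(y)+C$. The kinetic and nuclear energies of the added orbital are at most $C$. The variational principle for $H_{M+1}$ and Eq.~(\ref{ims}) now give
\begin{equation}
\mu_{M+1}\av{F_y^2}\le\av{F_y^2\,[U(y)+C]}+\tfrac12\av{|\nabla F_y|^2}.
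\label{insert}
\end{equation}

\subsection*{4. Proof of Eq.~(\ref{upper})}

{\em Step 1.} Take $F=1$ in Eq.~(\ref{remove}). Since $\av{\phi(x_1)}=M^{-1}\av{\sum_j\phi(x_j)}\ge0$,
\begin{equation}
0\le\tfrac14\|\nabla_1\Psi\|^2+\av{W'}\le\mu_M+C .
\label{kin}
\end{equation}
In particular $\mu_N\ge-C$ and $\mu_{N+1}\ge-C$.

{\em Step 2.} Let $M=N-1$ or $N$, and take $F_y=\Theta_y\phi_-(y)$ in Eq.~(\ref{insert}). Then $\frac12|\nabla F_y|^2\le\ell^{-2}\phi_-(y)^2+D(y)$. Use $U\le\phi+W$ and $\mu_{M+1}\ge-C$, and integrate over $y$:
\[
\Big\langle\int\Theta_y^2\,\phi_-(y)^3dy\Big\rangle\le\Big\langle\int\big[(C+W)\phi_-^2+D\big]\Big\rangle .
\]
By Eq.~(\ref{holes}), the left side is at least $\av b/2-|\Lambda|$. H\"older's inequality and Lemma (a) give $\int\rho_t\phi_-^2\le CM^{1/3}b^{2/3}$ for $0<t\le1$. The same bound therefore holds for $\int W\phi_-^2$, and it holds for $\int\phi_-^2$ by H\"older's inequality alone. With Lemma (e),
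\[
\av b\le C|\Lambda|^{1/3}\av b^{2/3}+C|\Lambda| .
\]
At fixed $L$ the quantity $b$ is bounded, so this implies
\begin{equation}
\av b\le C|\Lambda|\qquad(M=N-1,\ N).
\label{neg}
\end{equation}

{\em Step 3.} Let $M=N-1$, take $F_y=\Theta_y$ in Eq.~(\ref{insert}), and integrate over $y$. We have
\[
\int\Theta_y^2U(y)\,dy\le\int U_+=\int U_-\le\int(\phi_-+C)\le Cb,
\]
while $\int\Theta_y^2\,dy\ge|\Lambda|/2$. Equation (\ref{neg}) gives $\mu_N\le C$.

{\em Step 4.} From now on $M=N$. Take $F=\phi_+(x_1)$ in Eq.~(\ref{remove}). Since $\nabla v_1(0)=0$, we have $|\nabla F|^2\le|\nabla\phi(x_1)|^2+D(x_1)$. Step 3, Lemma (b) and (e), and permutation symmetry give
\[
\av{\phi_+(x_1)^3}\le C\av{m(x_1)^2}.
\]
By Lemma (c) and Eq.~(\ref{neg}), $\av{m(x_1)^3}\le C\av{m(x_1)^3}^{2/3}+C$. At fixed $L$ the function $m$ is bounded, so
\begin{equation}
\av{m(x_1)^3}\le C .
\label{mbound}
\end{equation}
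Lemma (d) now gives $\av{\int U^2}\le C|\Lambda|$. By Eq.~(\ref{parseval}), this is Eq.~(\ref{upper}). $\square$

\subsection*{5. Proof of Eq.~(\ref{lower})}

For $0<\epsilon<1$ put $w_\epsilon=4\pi\int_\epsilon^1p_t\,dt$, so that $v_\epsilon=v_1+w_\epsilon-4\pi(1-\epsilon)/|\Lambda|$. Let $K=H_N-E_N$. Let $K_\epsilon$ be the same operator with $v$ and $V$ replaced by $v_\epsilon$ and $V_\epsilon=P_\epsilon V$. At fixed $L$, Hardy's inequality and dominated convergence show that $(K_\epsilon-K)\Phi\to0$ in $L^2$ for every $\Phi\in H^1$.

{\em Step 1: the fourth moment of the momentum.} Let $T_1=-\frac12\Delta_1$. Let $K'=H_{N-1}-E_{N-1}$ act on electrons $2,\dots,N$. By Eq.~(\ref{uone}), the Schr\"odinger equation is
\[
(T_1+K'+W')\Psi=\big[\mu_N+c_N-V(x_1)-\phi(x_1)\big]\Psi .
\]
The right side has norm at most $C$, by $|\mu_N|\le C$, Lemma (b), and Eqs.~(\ref{hardy}), (\ref{kin}) and (\ref{mbound}).

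Take the scalar product with $T_1\Psi$. The operators $T_1$ and $K'$ are nonnegative and act on different variables, so $\langle T_1\Psi|K'\Psi\rangle\ge0$. Let $W'_\epsilon$ be $W'$ with $w$ replaced by $w_\epsilon$. Since $\Delta w_\epsilon=4\pi(p_1-p_\epsilon)\le4\pi p_1$,
\[
{\rm Re}\,\langle T_1\Psi|W'_\epsilon\Psi\rangle=\tfrac12\big\|\sqrt{W'_\epsilon}\,\nabla_1\Psi\big\|^2-\tfrac14\av{\Delta_1W'_\epsilon}\ge-\pi\av{\rho_1(x_1)}\ge-C .
\]
Letting $\epsilon\to0$ gives $\|T_1\Psi\|^2\le C+C\|T_1\Psi\|$. Hence
\begin{equation}
\|\Delta_1\Psi\|\le C .
\label{pfour}
\end{equation}

{\em Step 2: frequency moments.} Let $a(x)$ run over the two functions $\cos\Q\cdot x$ and $\sin\Q\cdot x$, and put $A=\sum_ja(x_j)$. Define
\[
I_k=\frac1N\sum_a\big\|K^{k/2}(A-\av A)\Psi\big\|^2 .
\]
Then $I_0=S_{inc}(\Q)$, and $I_1=Q^2/2$ by Eq.~(\ref{ims}). H\"older's inequality for the spectral measure of $K$ gives $I_1^3\le I_0^2I_3$, that is,
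\begin{equation}
S_{inc}(\Q)\ge I_1\sqrt{I_1/I_3}.
\label{holder}
\end{equation}

The operator $B=-[K,A]=\sum_j[\nabla a(x_j)\cdot\nabla_j+\frac12\Delta a(x_j)]$ is anti-Hermitian. Since $B\Psi\in H^1$, we have $NI_3=\sum_a\langle B\Psi|K|B\Psi\rangle<\infty$. For smooth $\Phi$,
\[
\tfrac12\langle\Phi|[[K_\epsilon,B],B]|\Phi\rangle=\langle B\Phi|K_\epsilon|B\Phi\rangle+{\rm Re}\,\langle K_\epsilon\Phi|B^2\Phi\rangle .
\]
Each term is continuous on $H^2$, so the identity holds for $\Phi=\Psi$. Because $K_\epsilon\Psi\to0$,
\[
NI_3=\lim_{\epsilon\to0}\tfrac12\sum_a\langle\Psi|[[K_\epsilon,B],B]|\Psi\rangle .
\]

After the sum over $a$, the kinetic part is a translation-invariant one-electron operator. Its value at momentum ${\bf p}$ is
\[
\tfrac12\sum_\pm\big(\tfrac12Q^2\pm\Q\cdot{\bf p}\big)^3=\tfrac12Q^2\big[\tfrac14Q^4+3(\Q\cdot{\bf p})^2\big].
\]
For the total potential energy $\mathcal V$, the double commutator is $(\sum_j\nabla a(x_j)\cdot\nabla_j)^2\mathcal V$. The first derivatives of $\mathcal V$ cancel in the sum over $a$, because $\sum_a|\nabla a|^2$ is constant. What remains is $\sum_{i,j}\cos(\Q\cdot x_{ij})(\Q\cdot\nabla_i)(\Q\cdot\nabla_j)\mathcal V$, with $x_{ij}=x_i-x_j$. Writing $\partial$ for the derivative along $\Q/Q$, we obtain
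\begin{equation}
\frac{I_3}{I_1}=\frac{Q^4}4+3\|\Q\cdot\nabla_1\Psi\|^2+\lim_{\epsilon\to0}\Big\langle\partial^2V_\epsilon(x_1)+\frac1N\sum_{i\ne j}(1-\cos\Q\cdot x_{ij})\,\partial^2v_\epsilon(x_{ij})\Big\rangle .
\label{third}
\end{equation}

{\em Step 3: bounds uniform in $L$, $\Q$ and $\epsilon$.} The second term of Eq.~(\ref{third}) is at most $CQ^2$, by Eq.~(\ref{kin}).

For the nuclear term, $V_\epsilon$ equals $P_1V-\sum_\alpha Z_\alpha w_\epsilon(\cdot-R_\alpha)$ up to a constant. The function $P_1V$ is smooth and independent of $L$, and $\int_0^1|\nabla g_t(x)|\,dt\le Ce^{-x^2/8}/x^2$. Thus $|\nabla V_\epsilon|\le C/d^2$. One integration by parts, with Eqs.~(\ref{hardy}) and (\ref{pfour}), gives
\[
\av{\partial^2V_\epsilon(x_1)}\le C\,\|\Psi/d(x_1)\|\,\|\nabla_1\Psi/d(x_1)\|\le C .
\]

In the last term of Eq.~(\ref{third}) write $\partial^2v_\epsilon=\partial^2v_1+\partial^2w_\epsilon$. Put $u=-\partial^2v_1$. The Fourier coefficient of $u$ at ${\bf q}$ lies between 0 and $4\pi e^{-q^2}/|\Lambda|$. Hence $u$ and $4\pi p_1-u$ are positive definite, and they remain so when multiplied by $\cos\Q\cdot x$. The terms with $i=j$ vanish and may be included. Therefore
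\[
\sum_{i,j}(\cos\Q\cdot x_{ij}-1)\,u(x_{ij})\le\sum_{i,j}\cos(\Q\cdot x_{ij})\,u(x_{ij})\le4\pi\sum_{i,j}\cos(\Q\cdot x_{ij})\,p_1(x_{ij})\le4\pi\sum_j\rho_1(x_j).
\]
By Lemma (b) and Eq.~(\ref{mbound}), $v_1$ contributes at most $C$.

For $w_\epsilon$, note that $(1-\cos\Q\cdot x)|\partial^2g_t(x)|\le\frac12Q^2x^2|\partial^2g_t(x)|\le CQ^2g_{2t}(x)$. Periodize this and integrate over $t$. The contribution of $w_\epsilon$ is at most
\[
CQ^2\Big\langle W'+\int_1^2\rho_t(x_1)\,dt\Big\rangle\le CQ^2,
\]
by Eqs.~(\ref{kin}) and (\ref{mbound}).

Altogether $I_3/I_1\le\frac14Q^4+C(1+Q^2)\le\frac14(Q^2+\kappa^2)^2$ for a suitable $\kappa$. Equation (\ref{holder}) then gives Eq.~(\ref{lower}). $\square$

\subsection*{6. Proof of the Proposition}

Averages now refer to the classical Gibbs measure, and constants may depend on $\beta$. We first recall the resampling argument of Ref.~\cite{cohen}. Let $U'$ be the potential of particles $2,\dots,N$, and let $J=|\Lambda|^{-1}\int e^{-\beta U'}$. Given these particles, $x_1$ has the density $e^{-\beta U'}/J|\Lambda|$. Hence $\av{Je^{\beta U'(x_1)}}=1$, and Eq.~(\ref{uone}) gives
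\begin{equation}
\av{Je^{\beta\phi(x_1)}}\le C .
\label{resample}
\end{equation}
Since $\int U'=0$, Jensen's inequality gives $J\ge1$. Thus $\av{\phi_+(x_1)^3}\le C$.

Since $v\ge-C$, we also have $J\ge c|\Lambda|^{-1}\int e^{-\beta U}$. Insert this in Eq.~(\ref{resample}) and average over the label of the particle. As $\sum_j\phi(x_j)\ge0$ implies $N^{-1}\sum_je^{\beta\phi(x_j)}\ge1$, we get $\av{\int e^{-\beta U}}\le C|\Lambda|$. Because $\int\phi_-^3\le\int U_-^3$, this gives $\av b\le C|\Lambda|$.

Parts (c) and (d) of the Lemma turn these two estimates into $\av{\int U^2}\le C|\Lambda|$, which is Eq.~(\ref{upper}). The upper bound in Eq.~(\ref{area}) follows as before. By translation invariance, the variance is the same for every center. $\square$

\end{document}
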